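# One higher symmetry forces Toda: the classification of integrable Klein–Gordon systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all indecomposable systems $u_{xy}=\nabla V(u)$, with any number of real fields and an arbitrary smooth potential, that have a translation-invariant higher symmetry or higher conservation law. Apart from linear systems, and the symmetries that every conformally invariant system inherits from its stress tensor, they are exactly the finite and affine Toda field theories and the sine-Gordon equation. The order of the symmetry is arbitrary, and it need not be polynomial. For one field we also determine all generalized symmetries of the nonlinear equations $u_{xy}=f(x,y,u)$.

## 1. Introduction

We study the systems
$$u_{xy}=f(x,y,u),\qquad u\in\Omega\subset\mathbb R^n, \tag{1}$$
where $\Omega$ is open and connected and $f$ is smooth. The main case is the field equation of $n$ scalar fields with a potential,
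$$u_{xy}=\nabla V(u). \tag{2}$$

### Previous results

*One field.* Zhiber and Shabat [ZS] proved that a nonlinear equation $u_{xy}=f(u)$ with a higher symmetry independent of $x,y$ is of Liouville, sine-Gordon or Tzitzeica type. For conservation laws see [DB, FG, F]. Boyko, Lokaziuk and Popovych [BLP] classified the Lie symmetries of the nonlinear scalar equations (1). They list the classification of generalized symmetries and conservation laws as open.

*Several fields.* Toda systems are known to be integrable [MOP, DS, FF]. The converse results known to us are partial.

* Shabat and Yamilov [SY] obtain the finite Cartan matrices, assuming an exponential nonlinearity and a complete set of characteristic integrals.
* Khastgir [Kh] and Gabai et al. [G+] recover affine Toda theories with two fields from the absence of particle production. The latter ask whether other integrable potentials exist.
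* Dorey and Polvara [DP] derive constraints for any number of fields, and leave open whether affine Toda theories are the only solutions.
* Zhong and Zhou [ZZ] outline a derivation of the $A_n$ potentials from a conserved rank-three tensor on $\mathrm{AdS}_2$.

We solve the problem with integrability defined, as in [ZS], by higher symmetries.

### Definitions

Let $(\cdot,\cdot)$ be the standard *bilinear* form on $\mathbb C^n$, and let $\partial_a=(a,\partial_u)$. Put $u_0=u$, $u_k=\partial_x^ku$ and $u_{-k}=\partial_y^ku$. The total derivatives on solutions of (1) are
$$D_y=\partial_y+\sum_{k\ge0}(u_{-k-1},\partial_{u_{-k}})+\sum_{k\ge1}(D_x^{k-1}f,\partial_{u_k})$$
and its mirror image $D_x$ under $x\leftrightarrow y$. Functions are smooth and depend on finitely many variables. They are defined for all $u\in\Omega$ and for the other variables in an open box.

A *symmetry* is an $\mathbb R^n$-valued function $G$ with $D_xD_yG=f_uG$. It is *higher* if it depends on some $u_k$ with $|k|\ge2$, and *autonomous* if it does not depend on $x,y$. An *integral* is a function $w$ with $D_yw=0$.

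For (2), and for (1) with $n=1$, the linearization is self-adjoint. Hence the characteristic of a nontrivial local conservation law is a nonzero symmetry [O, Chs. 4, 5]. We call the law higher or autonomous if its characteristic is.

A potential $V$ is *indecomposable* if no proper nonzero subspace of $\mathbb R^n$ is invariant under all the Hessians $V''(u)$. After a rotation, every system (2) splits locally into uncoupled indecomposable systems.

A potential is *conformal* if $\partial_\rho V-V$ is constant for some $\rho\in\mathbb R^n$. Then
$$T=(\rho,u_2)-\tfrac12(u_1,u_1)$$
is an integral, and $\xi u_1+\rho D_x\xi$ is a symmetry for every integral $\xi$. If $\xi$ is locally a function of $T,D_xT,\dots$, we call this symmetry and its mirror image *Virasoro symmetries*. They exist for $V=e^{u^1}W(u^2,\dots,u^n)$ with any $W$, so they do not indicate integrability.

A *Toda potential* is
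$$V=c+\sum_{\alpha\in\Sigma}a_\alpha e^{(\alpha,u)},\qquad a_\alpha\in\mathbb R\setminus\{0\},$$
where $\Sigma$ is a finite spanning subset of $\mathbb R^n\setminus\{0\}$ and $\big(2(\alpha,\gamma)/(\alpha,\alpha)\big)_{\alpha,\gamma\in\Sigma}$ is an indecomposable Cartan matrix of *finite* or *affine* type. Twisted types are included. Finite Toda potentials are conformal. Affine ones are not, because a positive combination of their exponents vanishes.

### New results

**Theorem A.** *Let $V$ be smooth, indecomposable and not a polynomial of degree at most two.*

1. *If $V$ is not conformal, the following are equivalent:*
   * *(a) system (2) has an autonomous higher symmetry;*
   * *(b) it has an autonomous higher conservation law;*
   * *(c) it has infinitely many linearly independent such laws;*
   * *(d) $V$ is an affine Toda potential, or $n=1$ and $V=c+a\cos(\lambda u+\mu)$.*
2. *If $V$ is conformal, system (2) has an autonomous symmetry that is not a sum of point and Virasoro symmetries if and only if $V$ is a finite Toda potential with $n\ge2$. For all other conformal $V$, every autonomous integral is locally a function of $T,D_xT,\dots$.*

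**Theorem B.** *Let $n=1$, and suppose that $f(x,y,\cdot)$ is not affine for any $(x,y)$.*

1. *Every symmetry of (1) that is not higher is a Lie point symmetry.*
2. *Let $G$ be a symmetry, and let $U_G$ be the open set of $(x,y)$ at which it depends on a derivative of order at least two. Near each point of a dense open subset of $U_G$, a transformation $\tilde x=X(x)$, $\tilde y=Y(y)$, $\tilde u=cu+g(x,y)$ reduces $f$ to one of*
$$e^u,\qquad \sin u,\qquad e^u\pm e^{-u},\qquad e^u\pm e^{-2u}. \tag{3}$$
3. *For $f=e^u$, the symmetries are the sums of functions $(D_x+u_1)\xi$, with $\xi$ an integral, and their mirror images. For the other $f$ in (3), a basis consists of $xu_1-yu_{-1}$, polynomials $G_m=u_m+\cdots$ and their mirror images. Here $m$ runs over the odd positive integers, omitting multiples of $3$ when $f=e^u\pm e^{-2u}$.*

Thus, for an equation nowhere equivalent to one in (3), the list in [BLP] contains all generalized symmetries, and every local conservation law comes from a point symmetry. The restriction to a dense subset is needed: $u_{xy}=e^u+ye^{-u}$ has the symmetry $u_3-\frac12u_1^3$ but changes type at $y=0$.

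The new content is the necessity in Theorem A for $n\ge2$ and the non-autonomous classification in Theorem B. Existence of the Toda symmetries is quoted in Section 7. We do not treat explicit $x,y$-dependence for $n\ge2$, or indefinite kinetic terms.

The proof studies the ideal of constant-coefficient operators that annihilate $V$. It uses the characteristic vector fields of [SY], called screening operators in [FF]. Lemma 3(d) is modelled on the root-string argument of [SY].

## 2. Splitting a symmetry

For a symmetry $G$ of (1), put $M=f_u$, $A_k=\partial G/\partial u_k$ and $B_k=A_{k-1}+D_xA_k$. Differentiating $D_yD_xG=MG$ with respect to $u_k$ gives
$$D_yB_k+\sum_{j>k}\binom{j-1}{k}B_j\,D_x^{j-1-k}M=MA_k,\qquad k\ge1. \tag{4}$$
The following splitting is standard; compare [ZS].

**Lemma 1.** *We have $G=G^+(x,y,u_1,u_2,\dots)+G^-(x,y,u_{-1},u_{-2},\dots)+C(x,y)u$, and*
$$D_xD_yG^+-MG^++C_yu_1=r(x,y,u) \tag{5}$$
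*for some function $r$.*

*Proof.* If $D_yh$ is independent of $u_{-1},u_{-2},\dots$, then $h$ is independent of $u_0,u_{-1},\dots$. By (4) and descending induction, this applies to every $A_k$ with $k\ge0$. Together with the mirror statement, it gives the decomposition.

Substitute the decomposition into the symmetry equation. The left side of (5) is independent of the $u_{-k}$, and all remaining terms are independent of the $u_k$, for $k\ge1$. This gives (5). ∎

The *order* of a function is the largest $k\ge1$ such that it depends on $u_k$, or $0$ if there is none.

In the rest of Sections 2–7, $V$ satisfies the hypotheses of Theorem A, and symmetries are autonomous.

**Lemma 2.** *If $G^+$ has order at most one, then $G^+=au_1+\mathrm{const}$ with $a\in\mathbb R$.*

*Proof.* Equation (4) with $k=2$ gives $(\nabla V,\partial_{u_1})A_1=0$. The values of $\nabla V$ span a nonzero invariant subspace, hence $\mathbb R^n$. So $A_1$ is constant. Equation (4) with $k=1$ gives $[A_1,V'']=0$.

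The symmetric and skew parts of $A_1$ both commute with all Hessians. By indecomposability, the symmetric part is scalar, and the skew part $J$ is zero or invertible. Moreover,
$$V'''(Ja,b,c)=-V'''(a,Jb,c)=V'''(a,b,Jc)=-V'''(Ja,b,c).$$
Since $V'''\not\equiv0$, we get $J=0$. ∎

## 3. The annihilator of the potential

In Sections 3–6 we write $G$ for $G^+$ and assume that its order is $s\ge2$. Apply constant-coefficient operators in $u$ to (5). Every $\phi=p(\partial_u)V$ then satisfies
$$D_x\sum_{k\ge1}A_kD_x^{k-1}\nabla\phi-\phi''G=r_\phi(u). \tag{6}$$

Let $\mathcal R$ be the algebra of smooth complex functions of $u_1,u_2,\dots$, and let $D$ be the restriction of $D_x$ to $\mathcal R$. Let $\mathcal O$ be any commutative $\mathbb C$-algebra. On $\mathcal R\otimes\mathcal O$, write $h\equiv h'$ if $h-h'$ is *constant*, that is, lies in $\mathcal O$. For $\gamma\in\mathcal O^n$ define
$$D_\gamma=D+(\gamma,u_1),\qquad q_\gamma=\sum_{k\ge0}(D_\gamma^k1)\,(\gamma,\partial_{u_{k+1}}).$$
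Call $\gamma$ *regular* if $(c,\gamma)$ is invertible for some $c\in\mathbb C^n$.

**Lemma 3.** *Let $h\in\mathcal R\otimes\mathcal O$ and $\alpha,\gamma\in\mathcal O^n$.*

* *(a) If $h$ has order $m\ge1$, then $D_\gamma h$ has order $m+1$.*
* *(b) If $D_\gamma h\equiv0$, then $h$ is constant and $D_\gamma h=0$. If also $\gamma$ is regular, then $h=0$.*
* *(c) $q_\alpha D_\gamma=D_{\alpha+\gamma}q_\alpha+(\alpha,\gamma)$.*
* *(d) If $h$ has order at most $m$ and $q_\alpha D_\gamma h=0$, then*
$$\prod_{j=0}^{m}\big(2(\alpha,\gamma)+j(\alpha,\alpha)\big)\,h=0.$$

*Proof.* Part (a) is clear. In (b), $h$ is constant by (a), and $D_\gamma h=(\gamma h,u_1)$ is constant only if $\gamma h=0$.

The derivations $[q_\alpha,D]$ and $(\alpha,u_1)q_\alpha$ agree on every $u_k$. Since $q_\alpha u_1=\alpha$, part (c) follows.

For (d), put $h_k=q_\alpha^kh$. Iterating (c) gives
$$D_{\gamma+k\alpha}h_k=-\tfrac k2\big(2(\alpha,\gamma)+(k-1)(\alpha,\alpha)\big)h_{k-1},\qquad k\ge1.$$
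By (a) the orders decrease, so $h_m$ is constant and $h_{m+1}=0$. Now use these relations for $k=m+1,m,\dots,1$. ∎

From now on let
$$I=\{p\in\mathbb C[\beta_1,\dots,\beta_n]:p(\partial_u)V=0\},\qquad \mathcal O=\mathbb C[\beta]/I.$$
Let $Z\subset\mathbb C^n$ be the zero set of $I$, and put $\Sigma=Z\setminus\{0\}$. The set $Z$ is nonempty and stable under complex conjugation.

For $h\in\mathcal R$, the function $D_yh$ is obtained from $q_\beta h$ by substituting $\beta=\partial_u$ and applying the result to $V$. Under the same substitution, $D_x$ corresponds to $D_\beta$. Comparing (6) at two values of $(u_1,u_2,\dots)$ therefore gives
$$D_\beta q_\beta G\equiv\beta\,(\beta,G)\quad\text{over }\mathcal O. \tag{7}$$
This identity can be evaluated at any point of $Z$, or localized there.

**Lemma 4.** *Over any $\mathcal O$-algebra in which $\beta$ is regular, there is a unique $\xi_\beta$ with $q_\beta G=\beta\xi_\beta$. It has order at most $s-1$, and*
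$$D_\beta\xi_\beta\equiv(\beta,G),\qquad q_\beta\xi_\beta=0. \tag{8}$$

*Proof.* Put $\xi_\beta=(c,q_\beta G)/(c,\beta)$. Then (7) gives the first relation in (8), hence the bound on the order. It also gives $D_\beta(q_\beta G-\beta\xi_\beta)\equiv0$, so $q_\beta G=\beta\xi_\beta$ by Lemma 3(b). Applying $q_\beta$ to the first relation gives $D_{2\beta}q_\beta\xi_\beta=0$, hence the second. ∎

In particular, each $\alpha\in\Sigma$ gives a function $\xi_\alpha\in\mathcal R$. Put
$$K_\alpha=G-\xi_\alpha u_1,\qquad N_\alpha=\{b\in\mathbb C^n:(b,K_\alpha)\equiv0\}.$$
Then
$$q_\alpha K_\alpha=0,\qquad(\alpha,K_\alpha)\equiv D\xi_\alpha. \tag{9}$$
For fixed $\alpha$, define over $\mathcal O$
$$\zeta=q_\beta G-\beta\xi_\alpha,\qquad F=(\beta-\alpha,K_\alpha).$$
Equations (7) and (9) give
$$D_\beta\zeta\equiv\beta F,\qquad q_\alpha F=0. \tag{10}$$

**Lemma 5.** *For $\alpha\in\Sigma$, let $\Pi_\alpha(\beta)=\prod_{j=0}^{s-1}\big(2(\alpha,\beta)+j(\alpha,\alpha)\big)$.*

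* *(a) If $N_\alpha=0$, then $\Pi_\alpha(\beta)\,\beta_i\,(\beta_j-\alpha_j)\in I$ for all $i,j$.*
* *(b) If $(\alpha,\alpha)=0$, then $b=\bar\alpha-\alpha$ belongs to $N_\alpha$, and $(b,\alpha)\ne0$.*

*Proof.* By (10), $\zeta$ has order at most $s-1$ and $q_\alpha D_\beta\zeta=0$. Lemma 3(d) gives $\Pi_\alpha\zeta=0$. Hence
$$\Pi_\alpha(\beta)\,\beta\,(\beta-\alpha,K_\alpha)\equiv0.$$
If $N_\alpha=0$, the differences of values of $K_\alpha$ span $\mathbb C^n$, which proves (a). For (b), evaluate at $\beta=\bar\alpha$ and use $(\alpha,\bar\alpha)>0$. ∎

The next three sections treat the three possibilities: some $N_\alpha$ is nonzero; $\Sigma$ is nonempty and all $N_\alpha$ vanish; $\Sigma$ is empty.

## 4. The conformal case

**Proposition 6.** *If $N_\alpha\ne0$ for some $\alpha\in\Sigma$, then $V$ is conformal and $G\equiv\xi u_1+\rho D\xi$ for a real integral $\xi$.*

*Proof.* Write $\xi=\xi_\alpha$ and $K=K_\alpha$. By Lemma 5(b), we can choose $0\ne b\in N_\alpha$ so that $(\alpha,\alpha)$ and $(b,\alpha)$ are not both zero. Put $l=(b,u_1)$ and $\theta=q_\beta\xi$. The function $l$ is not a zero divisor in $\mathcal R$.

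Applying $q_\beta$ to $(b,G)\equiv l\xi$ and to $(\alpha,G)\equiv D_\alpha\xi$ gives
$$(b,\zeta)=l\theta,\qquad(\alpha,\zeta)=D_{\alpha+\beta}\theta. \tag{11}$$
With (10) and Lemma 3(b), this yields three linear equations for $\theta$:
$$q_\alpha D_\beta(l\theta)=0,\qquad q_\alpha D_\beta D_{\alpha+\beta}\theta=0,\qquad D_\beta\big[(b,\beta)D_{\alpha+\beta}\theta-(\alpha,\beta)l\theta\big]=0. \tag{12}$$

*Step 1: $\theta=0$.* Suppose not. The ideal $\mathfrak a\subset\mathcal O$ generated by the values of $\theta$ is nonzero and finitely generated. So there is a surjective module homomorphism $\mathfrak a\to\mathcal O/\mathfrak m_\gamma=\mathbb C$ for some $\gamma\in Z$. The image $\vartheta\in\mathcal R$ of $\theta$ is nonzero and satisfies (12) with $\beta=\gamma$. Also $\theta\ne0$ over the local ring $\mathcal O_\gamma$.

Suppose that $(b,\gamma)\ne0$, and work over $\mathcal O_\gamma$, where $(b,\beta)$ is invertible. The third equation in (12) gives $(b,\beta)D_{\alpha+\beta}\theta=(\alpha,\beta)l\theta$. Comparing orders shows that $\theta$ is constant. Lemma 4 gives $q_\beta^2G=0$, so $q_\beta\zeta=-\beta\theta$. Applying $q_\beta$ to the first equation in (11) now gives $-(b,\beta)\theta=(b,\beta)\theta$. Thus $\theta=0$, a contradiction.

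Hence $(b,\gamma)=0$. The third equation becomes $(\alpha,\gamma)D_\gamma(l\vartheta)=0$, which forces $(\alpha,\gamma)=0$. By the choice of $b$, we have $\alpha+\gamma\ne0$. By Lemma 3(b,c), the first two equations reduce to $q_\alpha(l\vartheta)=0$ and $q_\alpha D_{\alpha+\gamma}\vartheta=0$. With $w=q_\alpha\vartheta$, they read
$$lw=-(b,\alpha)\vartheta,\qquad D_{2\alpha+\gamma}w=-(\alpha,\alpha)\vartheta.$$
If $(b,\alpha)=0$, then $w=0$. Otherwise, eliminating $\vartheta$ and comparing orders shows that $w$ is constant. Applying $q_\alpha$ to the first equation then gives $w=-w$. So $w=0$ in both cases, and $\vartheta=0$ by the choice of $b$. This is a contradiction.

*Step 2: conclusion.* The identity $\theta=0$ says that $\xi$ is an integral. The first equation in (11) holds for every $b\in N_\alpha$. Therefore
$$(a,\zeta)=0\quad\text{for all }a\in N:=N_\alpha+\mathbb C\alpha.$$
Take $a=\alpha$ and evaluate at $\beta=\bar\alpha$. This gives $\xi=\xi_{\bar\alpha}=\bar\xi$. So $K$ is real, and (9) gives $\bar\alpha-\alpha\in N_\alpha$. Thus $N$ is stable under conjugation.

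By (10), $(a,\beta)F\equiv0$ for $a\in N$. Applied to $V$, this says that
$$V''(u)a-\partial_aV(u)\,\alpha\in N_\alpha\quad\text{for all }u.$$
So $N$ is invariant under all Hessians, and $N=\mathbb C^n$.

By (9), $K\equiv\rho D\xi$ for a vector $\rho$. As $s\ge2$, the function $\xi$ is not constant. Hence $\rho$ is real and $(\rho,\alpha)=1$. Finally, $\beta F\equiv0$ gives $\beta\big((\rho,\beta)-1\big)=0$ over $\mathcal O$. This means that $\partial_\rho V-V$ is constant. ∎

## 5. The Toda case

**Proposition 7.** *If $\Sigma\ne\emptyset$ and $N_\alpha=0$ for all $\alpha\in\Sigma$, then $V$ is a Toda potential with exponents $\Sigma$, or $n=1$ and $V=c+a\cos(\lambda u+\mu)$.*

*Proof.*

*Step 1: finitely many exponentials.* Let $\alpha\in\Sigma$. Lemma 5(b) gives $(\alpha,\alpha)\ne0$, so $\Pi_\alpha(\alpha)\ne0$. By Lemma 5(a), $\alpha$ is an isolated point of $Z$ and $\mathcal O_\alpha=\mathbb C$. Hence $Z$ is finite, and $\mathcal O$ is the product of its local rings. The corresponding idempotents decompose $V$ as
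$$V=P(u)+\sum_{\alpha\in\Sigma}a_\alpha e^{(\alpha,u)},\qquad a_\alpha\ne0,$$
where $P\in\mathbb C[\partial_u]V$ is a polynomial.

A constant-coefficient operator with nonzero constant term is invertible on polynomials. So Lemma 5(a) gives $P''\alpha=0$ for every $\alpha\in\Sigma$. The span of $\Sigma$ is therefore invariant under all Hessians and under conjugation, so it equals $\mathbb C^n$. Hence $P=c+(b,u)$.

*Step 2: $b=0$.* Put $\partial=(b,\partial_{u_1})$. Equation (6) with $\phi=P$ shows that $\partial G$ is constant. Since $\partial D_\alpha=D_\alpha\partial+(\alpha,b)$, equation (8) gives
$$D_\alpha\partial\xi_\alpha\equiv-(\alpha,b)\xi_\alpha,\qquad D_\alpha\partial^k\xi_\alpha=-k(\alpha,b)\partial^{k-1}\xi_\alpha\quad(k\ge2).$$
The orders decrease, so $\partial^k\xi_\alpha=0$ for large $k$. If $(\alpha,b)\ne0$, descending induction shows that $\xi_\alpha$ is constant. Then $\alpha\in N_\alpha$ by (9), which is false. So $b$ is orthogonal to $\Sigma$, and $b=0$.

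*Step 3: Cartan integers.* Evaluating Lemma 5(a) at the other points of $\Sigma$ gives
$$2(\alpha,\gamma)/(\alpha,\alpha)\in\{0,-1,\dots,1-s\}\qquad(\alpha\ne\gamma\text{ in }\Sigma). \tag{13}$$
If $\Sigma\subset\mathbb R^n$, these numbers form a generalized Cartan matrix. It is indecomposable because $V$ is. Its symmetrization is a Gram matrix, hence positive semidefinite. So it is of finite or affine type [K, Ch. 4], and $V$ is a Toda potential.

*Step 4: non-real exponents.* Let $\alpha\in\Sigma$ and $\gamma=\bar\alpha\ne\alpha$. Since $(\alpha,\gamma)>0$, relation (13) shows that $(\alpha,\alpha)$ is real. We claim that $\gamma=-\alpha$. Suppose not. Then
$$\kappa:=(\alpha+\gamma,\alpha)=(\alpha+\gamma,\gamma)=\tfrac12(\alpha+\gamma,\alpha+\gamma)>0.$$
The following argument imitates the principal $\mathfrak{sl}_2$ of a hyperbolic Kac–Moody algebra.

Let $W_k$ be the vector space with basis the words of length $k$ in the letters $\alpha,\gamma$. Write $[a]$ for a one-letter word, and $\langle w\rangle\in\mathbb C^n$ for the sum of the letters of $w$. Define linear maps $H:W_k\to\mathcal R$, $\Psi:W_k\to W_{k+1}$ and $\Phi:W_{k+1}\to W_k$ by
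$$H[a]=\xi_a,\qquad H(aw)=q_aH(w),\qquad\Psi w=\alpha w+\gamma w,$$
$$\Phi(ab)=(a,b)\big([a]-[b]\big),\qquad\Phi(aw)=a\,\Phi(w)-(a,\langle w\rangle)\,w.$$
Here $a,b$ are letters, and $w$ has length at least two in the last formula. Lemma 3(c), Lemma 4 and induction give
$$D_{\langle w\rangle}H(w)=H(\Phi w) \tag{14}$$
for words of length at least two. So the orders decrease with the length, and $H=0$ on $W_{s+1}$.

On $W_1$, the eigenvalues of $\Phi\Psi$ are $0$ and $-2(\alpha,\gamma)<0$. On $W_k$ with $k\ge2$,
$$\Phi\Psi=\Psi\Phi-k\kappa.$$
The nonzero eigenvalues of $\Psi\Phi$ on $W_k$ are those of $\Phi\Psi$ on $W_{k-1}$. By induction, all eigenvalues of $\Phi\Psi$ on $W_k$ are negative for $k\ge2$. Hence $\Phi:W_{k+1}\to W_k$ is onto for $k\ge2$.

Descending induction in (14) gives $H=0$ on $W_2$. Then (14) with $w=\alpha\gamma$ gives $\xi_\alpha=\xi_\gamma$. By (9), $\alpha-\gamma\in N_\alpha$, a contradiction.

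So $\alpha$ is purely imaginary and $\pm\alpha\in\Sigma$. By (13), every other element of $\Sigma$ is orthogonal to $\alpha$. Indecomposability gives $n=1$ and $\Sigma=\{\pm\alpha\}$, which is the cosine potential. ∎

## 6. Polynomial potentials do not occur

**Proposition 8.** *The set $\Sigma$ is nonempty.*

*Proof.* Otherwise $Z=\{0\}$, so $V$ is a polynomial, of degree at least three. Let $\psi$ be a partial derivative of $V$, possibly $V$ itself, of degree exactly three. Put $\tau(a,b)=\nabla\partial_a\partial_b\psi$ for $a,b\in\mathbb R^n$, and let $L\ne0$ be the span of the values of $\tau$. By symmetry of third derivatives, $\tau(a,\cdot)=0$ for $a\perp L$. Hence $\tau(L,L)$ spans $L$.

*Step 1: $A_kb$ is constant for $b\in L$.* Take $\phi=\partial_a\psi$ in (6). Its Hessian $S=\tau(a,\cdot)$ is a constant real symmetric matrix. Differentiating (6) in $u$ shows that $D(A_1S)\equiv0$, so $A_1S$ is constant. Differentiating in $u_k$ gives, as in (4),
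$$D_y(A_{k-1}+DA_k)+(A_k+DA_{k+1})S=SA_k.$$
Here $A_0=0$, and $D_y$ refers to the potential $\phi$.

Multiply on the right by $S$. If $A_{k-1}S$ and $A_kS$ are constant, then $D(A_{k+1}S^2)\equiv0$. Since $S^2$ and $S$ have the same image, $A_{k+1}S$ is constant. The claim follows by induction.

*Step 2: $A_kL=0$ for $k\ge2$.* For $b\in L$ put
$$\delta_{\lambda,b}=\sum_{k\ge0}\lambda^k(b,\partial_{u_k}),\qquad P(\lambda)=\sum_{k\ge1}\lambda^kA_k.$$
Then $\delta_{\lambda,b}D_x=(D_x+\lambda)\delta_{\lambda,b}$. The vector $\delta_{\lambda,b}G=P(\lambda)b$ is constant, so $\delta_{\lambda,b}A_k=0$. Applying $\delta_{\lambda,b}$ to (6) gives
$$(D_x+\lambda)\sum_{k\ge1}A_k(D_x+\lambda)^{k-1}(\phi''b)=(\partial_b\phi'')G+\phi''P(\lambda)b+\partial_br_\phi. \tag{15}$$
Take $\phi=\psi$ and apply $\delta_{\mu,b'}$ with $b'\in L$:
$$P(\lambda+\mu)\tau(b,b')=\tau(b,P(\mu)b')+\tau(b',P(\lambda)b)+\partial_b\partial_{b'}r_\psi.$$
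The operator $\partial_\lambda\partial_\mu$ kills the right side. Hence $A_k\tau(b,b')=0$ for $k\ge2$.

*Step 3.* Let $L_1\supset L$ be the space of $b\in\mathbb R^n$ such that $A_1b$ is constant and $A_kb=0$ for $k\ge2$. Equation (15) holds for $b\in L_1$ and $\phi=V$, and its right side has degree at most one in $\lambda$.

If $k$ is the largest index for which $A_kV''(u)b$ is not identically zero, the left side has leading term $\lambda^kA_kV''b$. Indeed, the $A_j$ with $j>k$ kill the span of the values of $V''b$. It follows that $A_kV''b=0$ for $k\ge2$, and that $A_1V''b=V''A_1b$.

Thus $L_1$ is invariant under all Hessians, so $L_1=\mathbb R^n$. This contradicts $s\ge2$. ∎

## 7. Proof of Theorem A

We use the following existence theorem. Give $u_k$ the weight $k$.

**Theorem** (Drinfeld–Sokolov [DS]; see also [FF]). *Let $\Sigma$ be of affine type, and let $m$ be one of the infinitely many positive exponents of the corresponding affine Lie algebra. There is a polynomial in $u_1,u_2,\dots$, homogeneous of weight $m+1$ and not a total derivative, that is a conserved density of $u_{xy}=\sum a_\alpha\alpha e^{(\alpha,u)}$ for all values of the $a_\alpha$. The exponents are the odd numbers for $\Sigma=\{1,-1\}$, and the numbers congruent to $\pm1$ modulo $6$ for $\Sigma=\{1,-2\}$.*

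The characteristic $G_m$ of this law is nonzero, has weight $m$, and may be taken real. By Lemma 2 it is higher when $m\ge2$. The substitution $u\mapsto iu$ covers the cosine potential.

**Part 1.** The theorem just quoted gives (d)⇒(c), and (c)⇒(b)⇒(a) is immediate. For (a)⇒(d), exchange $x$ and $y$ if necessary so that $G^+$ has order at least two. Then apply Propositions 6–8.

**Part 2, existence.** Let $V$ be a finite Toda potential with $n\ge2$. Adjoining the negative of the highest root gives an affine Toda potential $\tilde V$. Take $G_m$ with $m\ge2$. It is a symmetry for both $V$ and $\tilde V$.

Suppose it is a sum of point and Virasoro symmetries for $V$. Then $G_m\equiv\xi u_1+\rho D\xi$ for some $\xi\in\mathcal R$. For an exponent $\alpha$ of $V$ we have $(\alpha,\rho)=1$, so (8) gives $\xi_\alpha=\xi$. Hence $N_\alpha\supset\rho^\perp\ne0$. By Proposition 6, $\tilde V$ is conformal, which is false.

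**Part 2, completeness.** Let $V$ be conformal, but not a finite Toda potential with $n\ge2$. The vector $\rho$ is unique, because the Hessians have no common kernel. For every autonomous symmetry,
$$G^+\equiv\xi u_1+\rho D\xi\quad\text{with an integral }\xi. \tag{16}$$
This follows from Lemma 2 and Propositions 6–8, except when $n=1$ and $\Sigma=\{\alpha\}$. In that case it is (8). The mirror statement holds for $G^-$, and the remainder $Cu+\mathrm{const}$ is a point symmetry.

It remains to show that every autonomous integral $w$ is locally a function of $T,DT,\dots$. Note that $w\in\mathcal R$. For $h\in\mathcal R$ define the vector-valued operator
$$h^\dagger g=\sum_{k\ge0}(-D)^k\big(g\,\partial h/\partial u_{k+1}\big).$$
It is the adjoint of the linearization of $h$ with respect to $u_1$. In particular, $T^\dagger\xi=-\xi u_1-\rho D\xi$. If $h$ is an integral, then $h^\dagger1$ is the characteristic of the conservation law $D_yh=0$, so it is a symmetry.

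The scalar operator $(\rho,T^\dagger)$ has order one and constant leading coefficient. Division gives
$$w^\dagger=T^\dagger\circ R+S,$$
where $R$ is a scalar differential operator and $(\rho,S)$ is multiplication by a function $s_0$.

Take $g=(D^NT)^2$, with $N$ larger than the orders of all coefficients of $S$. We have $(gw)^\dagger1=w^\dagger g+g^\dagger w$ and $g^\dagger w\in T^\dagger\mathcal R$. So (16) gives $Sg\equiv T^\dagger\eta$ for some $\eta\in\mathcal R$. Pairing with $\rho$ gives
$$s_0g\equiv-(\rho,\rho)D\eta-(\rho,u_1)\eta.$$
Hence $\eta$ has order at most $N+1$, and the right side is affine in $u_{N+2}$. Since $g$ is quadratic in $u_{N+2}$, we get $s_0=0$. Then $\eta=0$ by Lemma 3(b), and $Sg\equiv0$.

If $S_mD^m$ is the top term of $S$, differentiating in $u_{N+m+2}$ gives $S_mD^NT=0$. So $S=0$. Taking adjoints in $w^\dagger=T^\dagger\circ R$ shows that $dw$ is a combination of the differentials $d(D^jT)$. These are everywhere independent, so $w$ is locally a function of the $D^jT$. ∎

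## 8. Proof of Theorem B

Now $n=1$, and $\equiv$ denotes equality modulo functions of $(x,y)$. For $h=h(x,y,u_1,\dots,u_m)$,
$$\partial_{u_m}D_yh=D_yh_{u_m}\quad(m\ge1),\qquad\partial_{u_{m-1}}D_yh=D_yh_{u_{m-1}}+f_uh_{u_m}\quad(m\ge2). \tag{17}$$
An integral $w$ of order at most one satisfies $w_y+fw_{u_1}=0$, so it is a function of $x$. If $G$ is not higher, (4) shows that $A_1$ is such an integral. With the mirror statement and Lemma 1, this proves part 1.

For part 2, it suffices to find the reduction on some open subset of any given nonempty open subset of $U_G$. We may therefore shrink the box freely, keeping $\Omega$ fixed. Exchanging $x$ and $y$ if necessary, assume that $G^+$ has order $s\ge2$ and that $A_s$ vanishes nowhere.

Call $f$ *degenerate* on an open set of $(x,y)$ if $f_u=\alpha(x)f+\delta(x,y)$ there. This property is preserved by the transformations in the theorem. In Steps 1–3 we assume that $f$ is degenerate on no open set.

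**Step 1. On every smaller box, all integrals are functions of $x$, and $D_yv=f_u$ has no solution.**

Let $k\ge2$ be the least positive order of an integral on any smaller box, with $k=\infty$ if there is none.

Suppose $k<\infty$, and let $w$ be such an integral. By (17), $v=-w_{u_{k-1}}/w_{u_k}$ solves $D_yv=f_u$ wherever $w_{u_k}\ne0$. Use $w$ as a coordinate in place of $u_k$. Then $D_y$ has no $\partial_w$ component, and its coefficients on $u_1,\dots,u_{k-1}$ do not involve $w$. Fixing the value of $w$ gives a solution of order less than $k$.

So if either claim fails, there is a solution $v$ of order $m<k$. Suppose $m\ge2$. By (17) and minimality, $v_{u_m}=c(x)$, and $v_{u_{m-1}}+cv$ is a function of $x$. Differentiating in $u_m$ gives $c^2=0$, a contradiction. Hence $v=\alpha(x)u_1+d(x,y)$, and $f$ is degenerate. This too is a contradiction.

**Step 2. Removing the dependence on $x$.**

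Equation (4) with $k=s+1$ shows that $A_s$ is an integral, hence a function of $x$. Change $x$ by $X'=|A_s|^{-1/s}$, and change the sign of $G$ if needed, so that $A_s=1$. Equation (4) with $k=s$ and $k=s-1$ then shows that $w=-A_{s-2}/s$ satisfies
$$D_yw=D_xf_u.$$

If $w$ had order $m\ge3$, then $-w_{u_{m-1}}/w_{u_m}$ would solve $D_yv=f_u$. So $w$ has order at most two. By (17), $w_{u_2}$ is an integral, and then so is $w_{u_1u_1}$. Thus
$$w=a(x)u_2+\tfrac12b(x)u_1^2+c(x,y)u_1+d(x,y).$$
Substitution gives
$$f_{uu}=af_u+bf+c_y,\qquad f_{xu}=af_x+cf+d_y.$$
In particular, $f$ and all our identities extend analytically in $u$ to $\mathbb R$. Cross-differentiation gives
$$bf_x=(c-a')f_u-b'f-c_{xy}.$$
If $b=0$ on an interval, then $c=a'$ and $f$ is degenerate. So we may assume $b\ne0$.

A shift $\tilde u=u+g(x,y)$ preserves the form of $w$ and replaces $c$ by $c-bg_x$. Choose it so that $c=a'$. Then
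$$(bf)_x=0,\qquad f_{uu}=af_u+bf.$$
If $f$ and $f_u$ were proportional as functions of $u$ for all $(x,y)$ in an open set, their ratio would be a root of $\lambda^2=a(x)\lambda+b(x)$ depending only on $y$. It would be constant, and $f$ would be degenerate. So we may assume that $f$ and $f_u$ are linearly independent. Since $bf$ does not depend on $x$, the coefficients $a,b$ are constant, and $f=f(y,u)$.

**Step 3. The exponents.**

We claim that if $D_yh$ is polynomial in $u_1,u_2,\dots$, then so is $h=h(x,y,u_1,\dots,u_m)$. Use induction on $m$. By (17) and Step 1, a high $u_m$-derivative of $h$ is a function of $x$. So $h=\sum h_ju_m^j$, with each $h_j$ of lower order. The expressions $D_yh_j+(j+1)h_{j+1}D_x^{m-1}f$ are polynomial, and descending induction on $j$ proves the claim.

By (4) and descending induction, all $A_k$ are polynomial, and hence so is $G^+$. Let $\hat G$ be its part of highest weight $\sigma\ge s$, evaluated at a point $(x_0,y_0)$ where that part is nonzero.

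Differentiate (5) in $u$ and take the terms of weight $\sigma$. The result says that $\hat G$ is an autonomous symmetry of (2) with $V=f(y_0,u)$. As $b\ne0$ and $f,f_u$ are independent, this potential is neither quadratic nor conformal. By Lemma 2, $\hat G$ is higher.

Theorem A now determines the roots of $\lambda^2=a\lambda+b$. After scaling $u$,
$$f=p(y)e^u+q(y)e^{-ku}\quad(k=1,2),\qquad\text{or}\qquad f=p(y)\sin\big(u+q(y)\big).$$
A shift of $u$ by a function of $y$ and a change of $y$ give a form in (3).

**Step 4. The degenerate case.**

After shifting $u$ and possibly reversing $y$, we have $f=e^{\alpha(x)u}+h(x,y)$ with $\alpha\ne0$. Write $G$ for $G^+$. Then
$$D_yG=\mathcal YG+e^{\alpha u}\sum_{j\ge0}g_ju^j,\qquad\mathcal Y=\partial_y+\sum_{k\ge0}(\partial_x^kh)\,\partial_{u_{k+1}},$$
where the $g_j$ do not depend on $u$. Put $g_{-1}=0$. Separating the functions $1$ and $u^je^{\alpha u}$ in (5) gives $D_x\mathcal YG+C_yu_1\equiv0$, hence $\mathcal YG\equiv0$, and
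$$\alpha'g_{j-1}+(D_x+\alpha u_1)g_j+(j+1)u_1g_{j+1}\equiv\delta_{j0}\,\alpha G. \tag{18}$$

Suppose that $\alpha'\ne0$ on an interval. Descending induction in (18) shows that all $g_j$ and $G$ are polynomial in the $u_k$. Let $\sigma\ge2$ be the weight of $G$. The coefficient of $u^je^{\alpha u}$ in $D_x^ke^{\alpha u}$ has weight at most $k-j$. So $g_j$ has weight at most $\sigma-1-j$.

Denote the parts of these weights by hats, and evaluate at a point $(x_0,y_0)$ where $\hat G\ne0$. The definition of $g_0$ and (18) give
$$q_\alpha\hat G=\alpha\hat g_0,\qquad D_\alpha\hat g_0=\alpha\hat G,\qquad D_\alpha\hat g_1=-\alpha'\hat g_0.$$
As in Lemma 4, $q_\alpha\hat g_0=0$. Lemma 3(d) with $\gamma=\alpha$ gives $\hat g_1=0$. Then $\hat g_0=0$ and $\hat G=0$, a contradiction.

So $\alpha$ is constant, and we scale it to $1$. Lemma 3(a,c,d) and the last assertion of Lemma 3(b) remain valid with $D_x$ in place of $D$. As in Lemma 4, the function $\xi=g_0=q_1G$ satisfies
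$$G\equiv(D_x+u_1)\xi,\qquad q_1\xi=0.$$
Applying $\mathcal Y$, which commutes with $D_x$ on these functions, gives
$$(D_x+u_1)\mathcal Y\xi+h\xi\equiv0.$$
Lemma 3(d) gives $\mathcal Y\xi=0$, so $h\xi\equiv0$. Since $\xi_{u_{s-1}}=A_s\ne0$, we get $h=0$. This completes part 2.

For $f=e^u$, the same calculation shows that $\xi$ is an integral. Subtract $(D_x+u_1)\xi$ and its counterpart for $G^-$. The remainder is a point symmetry. By [BLP], it also has the form stated in part 3.

**Step 5. The other equations in (3).**

Here $f=pe^{\alpha u}+qe^{\gamma u}$, with nonzero complex constants and $\alpha\ne\gamma$. Let $G^+$ have order $s\ge2$.

Where $A_s\ne0$, the transformation in Step 2 makes both $e^{-\alpha g}/X'$ and $e^{-\gamma g}/X'$ independent of $x$. This forces $X''=0$. Hence $A_s$ is constant.

By Step 3 and differentiation in $u$, the polynomial $\hat G$ is a symmetry for all values of $p,q$. Its derivative with respect to its highest variable is an integral, hence constant. So its order equals its weight. Therefore $\sigma=s$, and after scaling $\hat G=u_s+\hat G^{(2)}+\cdots$, with $\hat G^{(2)}$ quadratic and the remaining terms of higher degree.

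The symmetry equation shows that $e^{\alpha u}\hat G$ and $e^{\gamma u}\hat G$ are total $x$-derivatives. Subtracting their quadratic parts shows that $uu_s$ is one too. So $s$ is odd.

If $(\alpha,\gamma)$ is the pair $1,-2$, take $f=\frac13(e^u-e^{-2u})=u-\frac12u^2+\cdots$. The quadratic part of the symmetry equation is
$$(D_xD_y-1)\hat G^{(2)}=\tfrac12D_x^s(u^2)-uu_s\qquad\text{on solutions of }u_{xy}=u.$$
Substitute $u=\epsilon_1e^{\omega x+\bar\omega y}+\epsilon_2e^{\bar\omega x+\omega y}$ with $\omega=e^{2\pi i/3}$. The coefficient of $\epsilon_1\epsilon_2$ on the left vanishes. So $\omega^s+\bar\omega^s=(-1)^s=-1$, and $3\nmid s$.

Thus $s$ is an exponent, and $G_s$ from Section 7 exists. The argument applied to $\hat G$ shows that $G_s$ can be normalized as $u_s+\cdots$. Subtracting $A_sG_s$ lowers the order of $G^+$. After repeating this on both sides, we reach a point symmetry. By [BLP], it is a combination of $u_1$, $u_{-1}$ and $xu_1-yu_{-1}$. ∎
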